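\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ue}{\underline{e}}
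\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}

\title[Onsager's theorem with transport noise]{Onsager's theorem and the Cauchy problem for 3D Euler equations with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euler equations, transport noise, Onsager's conjecture, convex integration}

\begin{document}

\begin{abstract}
For every $\vartheta<1/3$ we construct global, probabilistically strong, $\vartheta$-H\"older solutions of the 3D Euler equations with Stratonovich transport noise. Their kinetic energy follows any given positive $C^1$ profile up to a stopping time which is large with high probability. The exponent is optimal, since above $1/3$ the energy is conserved. We also show that every H\"older continuous divergence-free initial datum has global solutions, and that these are not unique in law. The noise is never mollified. We remove it through the solution operator of the Leray-projected linear equation, which we factor into the stochastic flow and an operator of order zero.
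\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations on $\T^3=(\R/2\pi\Z)^3$ driven by transport noise:
\begin{align}\label{eq:euler}
\begin{cases}
du+(u\cdot\nabla)u\,dt+\sum_{k\in I}(\sigma_k\cdot\nabla)u\bullet dB^k+\nabla d\Pi=0,\\
\dvg u=0.
\end{cases}
\end{align}
The index set $I$ is finite and the fields $\sigma_k$ are smooth and divergence-free. The $B^k$ are independent Brownian motions on a stochastic basis $(\Omega,\mathcal F,\{\mathcal F_t\},\mathbb P)$ satisfying the usual conditions, and $\bullet$ stands for Stratonovich integration. The semimartingale $\Pi$ is the time integral of the pressure. Let $\cQ=\nabla\Delta^{-1}\dvg$, let $\cP=\Id-\cQ$ be the Leray projector, and put $G_k=\cP(\sigma_k\cdot\nabla)$. Applying $\cP$ eliminates $\Pi$ and leads to the usual notion of solution, which we write in It\^o form.

\begin{definition}\label{def:sol}
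A probabilistically strong, analytically weak solution of \eqref{eq:euler} is an adapted divergence-free process $u$ with paths in $C([0,\infty),L^2)$ such that, for every smooth divergence-free $h$, almost surely for all $t\ge0$,
\begin{align*}
\langle u(t),h\rangle=\langle u(0),h\rangle+\int_0^t\langle u,(u\cdot\nabla)h\rangle\,ds
+\sum_{k}\int_0^t\langle u,G_kh\rangle\,dB^k+\frac12\sum_k\int_0^t\langle u,G_k^2h\rangle\,ds.
\end{align*}
\end{definition}

Transport noise improves the well-posedness theory of several equations \cite{FGP,FL}, so it is natural to ask whether it raises or lowers the regularity at which Euler flows become flexible. Hofmanov\'a, Lange and Pappalettera \cite{HLP} were the first to apply convex integration in this setting. Their main theorem gives global solutions with prescribed energy up to a stopping time, for H\"older exponents below about $2.76\times10^{-9}$. They ask whether the exponent can be brought up to $1/3$, and they leave open the existence of global solutions for given initial data. We answer both questions for \eqref{eq:euler}:
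\begin{itemize}
\item[\emph{i})] global solutions with prescribed energy up to a stopping time exist for every exponent $\vartheta<1/3$, while solutions with exponent $\vartheta>1/3$ conserve energy;
\item[\emph{ii})] every H\"older continuous divergence-free datum has infinitely many global H\"older solutions with different laws.
\end{itemize}

\subsection{The pressure}\label{ssec:pressure}
For a solution of \eqref{eq:euler} one has $d\Pi=p\,dt+\sum_kp_k\bullet dB^k$, where
\begin{align*}
p=-\Delta^{-1}\dvg\dvg(u\otimes u),\qquad p_k=-\Delta^{-1}\dvg((u\cdot\nabla)\sigma_k).
\end{align*}
The terms $p_k$ are absent from \cite[Definition 1.1]{HLP}. That definition asks that $u$ be divergence-free, that $(u,p)$ be continuous in $L^2$, and that for \emph{every} smooth field $h$ the process $\langle u,h\rangle$ be a semimartingale with
\begin{align}\label{eq:HLPdef}
d\langle u,h\rangle=\big(\langle u,(u\cdot\nabla)h\rangle+\langle p,\dvg h\rangle\big)dt+\sum_k\langle u,(\sigma_k\cdot\nabla)h\rangle\bullet dB^k.
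\end{align}
Such a $u$ is a solution in the sense of Definition \ref{def:sol}, and the two notions agree when the $\sigma_k$ are constant. In general, however, \eqref{eq:HLPdef} is overdetermined.

\begin{prop}\label{prop:pressure}
Suppose that $\{\sigma_k\}$ contains the twelve fields $\sin(x_i)\mathbf e_j$ and $\cos(x_i)\mathbf e_j$, $i\ne j$. Then every $u$ as in \eqref{eq:HLPdef} is almost surely constant in space and time.
\end{prop}
\begin{proof}
For $h=\nabla\pi$ the left side of \eqref{eq:HLPdef} vanishes. So does the quadratic variation of the right side, which is $\sum_k\int\langle u,(\sigma_k\cdot\nabla)\nabla\pi\rangle^2dt$. Letting $\pi$ run over a countable dense set, we get $\sum_{l,m}\partial_l\sigma_k^m\,\partial_mu^l=0$ for all $k$ and $t$. The twelve fields give $\cos(x_i)\partial_ju^i=\sin(x_i)\partial_ju^i=0$, hence $\partial_ju^i=0$ for $i\neq j$. Thus $u^i$ depends on $x_i$ only, and averaging $\dvg u=0$ over the other two variables gives $\partial_iu^i=0$. Finally, constant test functions show that $u$ does not depend on $t$.
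\end{proof}

For this noise, therefore, \cite[Theorem 1.3]{HLP} cannot hold literally for a profile that is non-constant near $t=0$, and the martingale part of the pressure has to be allowed. We compare our results with the statements of \cite{HLP} read in this way. No result of \cite{HLP} is used in the proofs.

\subsection{Flow transformation and reformulation of the problem}
Let $\phi_t$ be the flow of volume preserving diffeomorphisms generated by $d\phi_t=\sum_k\sigma_k(\phi_t)\bullet dB^k$. Composition with $\phi_t$ removes the transport term from \eqref{eq:euler}, but not the terms $\nabla p_k\bullet dB^k$. We use instead the solution operator $S(t)$ of the linear equation
\begin{align}\label{eq:linear}
dz+\sum_kG_kz\bullet dB^k=0,\qquad\dvg z=0.
\end{align}
We shall see that $(S(t)f)\circ\phi_t=A(t)f$, where $A(t)$ obeys the same estimates as a pseudodifferential operator of order zero. By Proposition \ref{prop:ito}, it then suffices to find adapted solutions of the pathwise equation
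\begin{align}\label{eq:mild}
S(t)^{-1}u(t)=u(0)-\int_0^tS(s)^{-1}\cP\dvg(u\otimes u)(s)\,ds.
\end{align}

\subsection{Main results}
We say that a solution is \emph{of class $\vartheta$} if almost surely
\begin{align*}
u\in C([0,\infty),C^\vartheta(\T^3,\R^3)),\qquad u\circ\phi\in C^\vartheta_{loc}([0,\infty),C(\T^3,\R^3)).
\end{align*}
This is the regularity of the velocity considered in \cite{HLP}. An \emph{energy profile} is a function $e\in C^1([0,\infty))$ with $\inf e>0$ and $\|e\|_{C^1}\coloneqq\sup|e|+\sup|e'|<\infty$.

\begin{thm}[Global strong existence up to the Onsager exponent]\label{thm:main}
Given $\varkappa\in(0,1)$ and $T<\infty$, there is a stopping time $\ft$ with $\mathbb P\{\ft\ge T\}\ge\varkappa$ for which the following holds. For every $\vartheta\in(0,1/3)$ and every energy profile $e$, equation \eqref{eq:euler} has a global probabilistically strong, analytically weak solution of class $\vartheta$, with deterministic initial value, such that almost surely
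\begin{align*}
\int_{\T^3}|u(x,t)|^2dx=e(t)\qquad\forall t\in[0,\ft].
\end{align*}
\end{thm}

\begin{thm}[Non-uniqueness]\label{thm:nonuniq}
If two energy profiles agree on $[0,T']$ for some $T'>0$, then the corresponding solutions in Theorem \ref{thm:main} can be chosen to agree on $[0,T']$.
\end{thm}

\begin{thm}[The Cauchy problem]\label{thm:cauchy}
Let $\ft$ be as in Theorem \ref{thm:main}. Let $\vartheta\in(0,1/3)$, $\varepsilon>0$, and let $\uin$ be a divergence-free field in $C^{\vartheta'}$ for some $\vartheta'>\vartheta$. For every energy profile $e$ there is $c_0$ such that, for each $c\ge c_0$, equation \eqref{eq:euler} has a global probabilistically strong, analytically weak solution of class $\vartheta$ with $u(0)=\uin$ and, almost surely, $\|u(t)\|_{L^2}^2=c\,e(t)$ for $\varepsilon\le t\le\ft$.
\end{thm}

Take $\varkappa>1/2$ and $T>\varepsilon$. Then solutions with different prescribed energies at time $T$ have different laws. Hence uniqueness in law fails for every datum in Theorem \ref{thm:cauchy}. By Theorem \ref{thm:nonuniq}, for suitable data it fails even among solutions whose energy strictly decreases on $[0,\ft]$. The range of exponents in Theorem \ref{thm:main} cannot be extended beyond $1/3$:

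\begin{thm}[Energy conservation]\label{thm:rigid}
If a solution of \eqref{eq:euler} has paths in $L^3_{loc}([0,\infty),C^\vartheta)$ for some $\vartheta>1/3$, then almost surely $\|u(t)\|_{L^2}=\|u(0)\|_{L^2}$ for all $t\geq0$.
\end{thm}

We make no claim at the endpoint $\vartheta=1/3$. As in \cite{HLP}, the energy is not prescribed after time $\ft$.

\subsection{Bibliographic discussion}
Without noise, conservation of energy above $1/3$ was proved by Constantin, E and Titi \cite{CET}. The flexible side was opened by De Lellis and Sz\'ekelyhidi \cite{DLS} and settled by Isett \cite{Is}, who combined his gluing technique with the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} then prescribed the energy, and Khor, Miao and Ye \cite{KMY} prescribed the initial datum.

For \emph{additive} noise, L\"u, L\"u and Zhu \cite{LLZ} proved the Onsager theorem and solved the Cauchy problem in H\"older spaces; see also \cite{PT,CZ,LZ}. Together with \cite{HLP}, theirs is the work closest to ours. For transport noise, we know of no improvement of the exponent in \cite{HLP}. Goodair \cite{Go} constructed local regular solutions of \eqref{eq:euler}. Gess and Lasarzik \cite{GL} obtained global probabilistically strong solutions for general data, in a measure-valued sense. The need for a semimartingale pressure is well known in this literature, see for instance \cite{GL,KTW}.

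\subsection{Main novelties}
The architecture of our iteration is that of \cite{Is,BDSV}: gluing, Mikado flows, and cutoffs depending on both space and time to control the energy. From \cite{HLP} we take the use of the stochastic flow, the rough path stopping times, and the idea of starting at a negative time. Following \cite{KMY,LLZ} we insert the datum in the first glued solution, and as in \cite{LLZ} we obtain global solutions by restarting at stopping times. The following points are specific to this paper.
\begin{enumerate}
\item The constructions of \cite{HLP,LLZ} mollify the noise, whereas ours is exact in the noise at every step. The factorization of $S(t)$ is a stochastic version of the classical description of the propagator of a first order system with scalar principal part. We obtain it by solving a linear rough equation in an algebra of operators which have good commutators with all divergence-free vector fields.
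\item We do not mollify the approximate equation in space either, since this would create a martingale error. Only the data of the local solutions are mollified, and the defect is measured in a single norm of negative order.
\item We reset the linear flow on each gluing interval, of length $\tau$. In the resulting frame the stress is differentiable in time, and the noise perturbs the interaction of the Mikado flows by a relative error $\tau^\gamma$, with $\gamma>1/3$ fixed. When the frequencies grow slowly, this is much smaller than the gain required in one step.
\end{enumerate}

\subsection{Frequently used notation}
We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing and $\|\cdot\|_r$ for the norm of $C^r=B^r_{\infty,\infty}(\T^3)$, $r\notin\Z$. For $r>0$ this is the H\"older space. Estimates of time dependent functions are uniform on the time interval under consideration. For $\alpha\in(0,1)$ we set $\cI_\alpha=\{\alpha-1,\alpha,\alpha+1,\dots\}$ and, for $r\in\cI_\alpha$,
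\begin{align*}
\cM_r(U,f)\coloneqq\|U\|_{1+\alpha}\|f\|_r+\mathbf 1_{\{r>1+\alpha\}}\|U\|_r\|f\|_{1+\alpha}.
\end{align*}
The norm $\|f\|_{\alpha-1}$ is equivalent to $\inf\{\|g_0\|_\alpha+\|g\|_\alpha:f=g_0+\dvg g\}$, componentwise. In particular
\begin{align}\label{eq:dual}
|\langle f,g\rangle|\lesssim\|f\|_{\alpha-1}\|g\|_{1+\alpha}.
\end{align}
We fix a real, even $j\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and let $J_\ell$ be the Fourier multiplier with symbol $j(\ell\,\cdot)$. For $r\le r'$ and $\ell\le1$,
\begin{align}\label{eq:moll}
\|J_\ell f\|_{r'}\lesssim\ell^{r-r'}\|f\|_r,\qquad\|J_\ell f-f\|_r\lesssim\ell^{r'-r}\|f\|_{r'}.
\end{align}
For a diffeomorphism $\psi$ and an operator $H$ we put
\begin{align*}
\cC_\psi f=f\circ\psi,\qquad H^\psi=\cC_\psi H\cC_\psi^{-1},\qquad\psi^*U=(\nabla\psi)^{-1}\,U\circ\psi.
\end{align*}
Then $\cC_\psi(U\cdot\nabla f)=(\psi^*U)\cdot\nabla\cC_\psi f$. If $\psi$ preserves volume, then $\dvg\psi^*U=\cC_\psi\dvg U$, and consequently $\cC_\psi$ is bounded on $C^r$ for all $r\in\cI_\alpha$, including $r=\alpha-1$. Finally, $(\dvg(f\otimes g))^i=\sum_j\partial_j(f^ig^j)$.

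\section{Preliminaries and main iterative proposition}

\subsection{Rough paths and stopping times}
Fix $\gamma\in(1/3,1/2)$ and let $\mathbf B=(B,\mathbb B)$ be the Stratonovich lift of $B$. The process $\varrho(t)=[B]_{\gamma,[0,t]}+[\mathbb B]_{2\gamma,[0,t]}$ is adapted and starts from $0$. It is continuous, because $\mathbf B$ is H\"older with an exponent larger than $\gamma$. Define
\begin{align*}
\ft_L\coloneqq L\wedge\inf\{t\ge0:\varrho(t)\ge L\},\qquad L=0,1,2,\dots
\end{align*}
Then $\ft_L\uparrow\infty$ almost surely. The stopping time of Theorem \ref{thm:main} is $\ft=\ft_{L_0}$, with $L_0\geq1$ so large that $\mathbb P\{\ft_{L_0}\ge T\}\ge\varkappa$.

The flow $\phi_{s,t}=\phi_t\circ\phi_s^{-1}$ coincides almost surely with the flow of the rough equation driven by $\mathbf B$. The flow and Euler estimates of \cite[Chapters 10, 11, 17]{FV}, applied to $\phi$ and its spatial derivatives, give for $0\le s\le t\le\ft_L$
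\begin{align}\label{eq:flow}
\|\phi_{s,t}^{\pm1}-\id\|_{C^N}\le C|t-s|^\gamma,\qquad
\Big\|\phi_{s,t}-\id-\sum_k\sigma_kB^k_{s,t}\Big\|_{C^N}\le C|t-s|^{2\gamma}.
\end{align}
The constant is deterministic and depends on $L,N,\gamma$ and the $\sigma_k$.

\subsection{Operators of order zero}
Let $\Psi^m$ be the Fr\'echet space of matrix pseudodifferential operators on $\T^3$ with symbols in $S^m_{1,0}$. The algebra $\Psi^0$ contains $\cP$, $\cQ$ and multiplication by smooth matrices. We use two standard facts, see \cite[Section 18.1]{Ho} and \cite{RT}.
\begin{itemize}
\item The bilinear map $(X,H)\mapsto[X\cdot\nabla,H]$ is continuous from $C^\infty\times\Psi^m$ to $\Psi^m$.
\item The map $H\mapsto H^\psi$ is continuous on $\Psi^0$, uniformly for $\psi^{\pm1}$ bounded in $C^\infty$.
\end{itemize}

\begin{lem}\label{lem:conj}
Fix $H\in\Psi^0$ and a continuous seminorm $|\cdot|$ on $\Psi^0$. Let $\psi=\id+X$ range over a family of diffeomorphisms with $\psi^{\pm1}-\id$ bounded in $C^\infty$. Then, for some $N$,
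\begin{align*}
|H^\psi-H|\lesssim\|X\|_{C^N},\qquad|H^\psi-H-[X\cdot\nabla,H]|\lesssim\|X\|_{C^N}^2.
\end{align*}
\end{lem}
\begin{proof}
If $\|\nabla X\|_{L^\infty}\ge1/2$, both bounds follow from the two facts above. Otherwise $\psi_\theta=\id+\theta X$, $\theta\in[0,1]$, is a diffeomorphism. The field $X_\theta=X\circ\psi_\theta^{-1}$ satisfies $\partial_\theta X_\theta=-X_\theta\cdot\nabla X_\theta$, and $\partial_\theta\cC_{\psi_\theta}=\cC_{\psi_\theta}X_\theta\cdot\nabla$. Hence
\begin{align*}
\partial_\theta H^{\psi_\theta}=[X_\theta\cdot\nabla,H]^{\psi_\theta},\qquad
\partial_\theta^2H^{\psi_\theta}=\big([X_\theta\cdot\nabla,[X_\theta\cdot\nabla,H]]+[\partial_\theta X_\theta\cdot\nabla,H]\big)^{\psi_\theta}.
\end{align*}
These are of size $\|X\|_{C^N}$ and $\|X\|^2_{C^N}$, and Taylor's formula concludes the proof.
\end{proof}

We solve equations in a larger algebra, whose norms are submultiplicative. Let $A$ be a linear operator on smooth vector fields, $\alpha\in(0,1)$ and $N\ge1$. Put $|A|_{\alpha,N}=c_1+c_2$, where $c_1,c_2$ are the best constants such that
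\begin{align*}
\|Af\|_r\le c_1\|f\|_r,\qquad\|[U\cdot\nabla,A]f\|_r\le c_2\cM_r(U,f)
\end{align*}
for all $r\in\cI_\alpha$ with $r\le N+\alpha$, all smooth $f$, and all smooth divergence-free $U$. Let $\cA$ be the space of operators for which all these norms are finite. Elements of $\cA$ act on H\"older fields by density, which we use without comment.

\begin{lem}\label{lem:algebra}
\begin{itemize}
\item[$i$)] $\cA$ is complete, and $|AA'|_{\alpha,N}\le|A|_{\alpha,N}|A'|_{\alpha,N}$.
\item[$ii$)] If $\psi$ preserves volume, then $|A^\psi|_{\alpha,N}\lesssim|A|_{\alpha,N}$, uniformly for $\psi^{\pm1}$ bounded in $C^\infty$.
\item[$iii$)] $\Psi^0$ embeds continuously in $\cA$.
\end{itemize}
\end{lem}
\begin{proof}
The defining inequalities pass to limits, which gives completeness. Submultiplicativity follows from $[U\cdot\nabla,AA']=[U\cdot\nabla,A]A'+A[U\cdot\nabla,A']$. Part $ii$) follows from $[U\cdot\nabla,A^\psi]=[((\psi^{-1})^*U)\cdot\nabla,A]^\psi$. Part $iii$) is proved in Appendix \ref{app:besov}.
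\end{proof}

\subsection{The linear flow}

\begin{prop}\label{prop:S}
There is an adapted continuous process $A(t)$, with values in the invertible elements of $\cA$ and $A(0)=\Id$, such that $S(t)\coloneqq\cC_{\phi_t}^{-1}A(t)$ has the following properties.
\begin{itemize}
\item[$i$)] $S(t)$ is a bijection of the space of smooth divergence-free fields, and on this space it preserves the $L^2$ norm and the mean.
\item[$ii$)] For smooth divergence-free $f$, the process $z=S(t)f$ solves \eqref{eq:linear}.
\item[$iii$)] Let $S_{s,t}=S(t)S(s)^{-1}$ and $A_{s,t}=\cC_{\phi_{s,t}}S_{s,t}$. For $s\le t\le\ft_L$ we have
\begin{align*}
|A_{s,t}^{\pm1}-\Id|_{\alpha,N}+|A(t)-A(s)|_{\alpha,N}\le C|t-s|^\gamma,
\end{align*}
with a deterministic constant depending on $L,\alpha,N,\gamma$ and the $\sigma_k$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1}. Define $H_k\in\Psi^0$ by $H_kf=\cQ((f\cdot\nabla)\sigma_k)$. Since $\dvg\sigma_k=0$, we have
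\begin{align}\label{eq:Hk}
\dvg(\sigma_k\cdot\nabla f-H_kf)=\sigma_k\cdot\nabla\dvg f,\qquad G_kf=\sigma_k\cdot\nabla f-H_kf\quad\text{if }\dvg f=0.
\end{align}
Let $M_k(t)=H_k^{\phi_t}=(H_k^{\phi_{s,t}})^{\phi_s}$. Lemma \ref{lem:conj} and \eqref{eq:flow} give, in every seminorm of $\Psi^0$ and for $s\le t\le\ft_L$,
\begin{align*}
M_k(t)-M_k(s)=\sum_j[\sigma_j\cdot\nabla,H_k]^{\phi_s}B^j_{s,t}+O(|t-s|^{2\gamma}).
\end{align*}
They also show that $s\mapsto[\sigma_j\cdot\nabla,H_k]^{\phi_s}$ is $\gamma$-H\"older. By Lemma \ref{lem:algebra}, $M_k$ is thus an $\cA$-valued path controlled by $B$, with deterministic bounds on $[0,\ft_L]$.

\emph{Step 2}. We solve
\begin{align}\label{eq:RDE}
A(t)=\Id+\sum_k\int_0^tM_kA\,d\mathbf B^k.
\end{align}
Take the maximum of finitely many norms $|\cdot|_{\alpha,N}$ and work in the Banach algebra obtained by completion. On an interval $[s,s']\subset[0,\ft_L]$, consider the controlled paths with initial value $\Id$ and initial Gubinelli derivative $(M_k(s))_k$. The map
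\begin{align*}
Y\mapsto\Big(\Id+\sum_k\int_s^\cdot M_kY\,d\mathbf B^k,\ (M_kY)_k\Big)
\end{align*}
is affine on this set. By the estimate for rough integrals \cite[Theorem 4.10]{FH}, its Lipschitz constant is at most $C(s'-s)^\gamma$. So on intervals of a deterministic length there is a unique solution $Y_s$, and $|Y_s(t)-\Id|\le C(t-s)^\gamma\le1/2$. In particular $Y_s(t)$ is invertible. Multiplying finitely many of these solutions we obtain the unique solution of \eqref{eq:RDE} on $[0,\ft_L]$. It is invertible, $A^{\pm1}$ is bounded, and $(A(t)A(s)^{-1})^{\pm1}-\Id=O(|t-s|^\gamma)$.

By uniqueness, the solutions and their inverses are compatible for different choices of norms and of $L$. Since $\cA$ is complete, they define an $\cA$-valued path. It is adapted, being a limit of Picard iterates. Part $iii$) now follows from Lemma \ref{lem:algebra} and the identity $A_{s,t}=\cC_{\phi_s}^{-1}A(t)A(s)^{-1}\cC_{\phi_s}$.

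\emph{Step 3}. Rough integrals of adapted controlled integrands agree with Stratonovich integrals \cite[Proposition 5.1, Corollary 5.2]{FH}. Hence $d(Af)=\sum_kM_kAf\bullet dB^k$ for smooth $f$. Let $z=Sf$ and let $h$ be smooth. Applying the product rule to $\langle z,h\rangle=\langle Af,h\circ\phi\rangle$ we get
\begin{align*}
dz=-\sum_k(\sigma_k\cdot\nabla z-H_kz)\bullet dB^k.
\end{align*}
This holds in every Sobolev space, because $z$ is continuous with values in $C^\infty$. By \eqref{eq:Hk}, $d\dvg z=-\sum_k\sigma_k\cdot\nabla\dvg z\bullet dB^k$. Since $\sigma_k\cdot\nabla$ is skew-symmetric, It\^o's formula gives $\|\dvg z(t)\|_{L^2}=\|\dvg f\|_{L^2}$. So $z(t)$ is divergence-free if and only if $f$ is, and in that case $z$ solves \eqref{eq:linear}. On divergence-free fields $G_k$ is skew-symmetric and $G_kz$ has mean zero, so the norm and the mean are conserved. By density, the exceptional null set can be taken independent of $f$.
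\end{proof}

\subsection{Localization}
Let $L\ge1$ and $t_*\in\{-1,0,\ft_{L-1}\}$, and put $\theta(t)=((t_*+t)\vee0)\wedge\ft_L$. We call the family
\begin{align*}
\big(\phi_{\theta(s),\theta(t)},\,S_{\theta(s),\theta(t)},\,A_{\theta(s),\theta(t)}\big)_{0\le s\le t<\infty},
\end{align*}
for a fixed $\omega$, an \emph{$L$-driver}. When a driver has been fixed we denote it simply by $(\phi_{s,t},S_{s,t},A_{s,t})$. By \eqref{eq:flow}, Proposition \ref{prop:S} and Lemmas \ref{lem:conj} and \ref{lem:algebra},
\begin{align}\label{eq:driver}
\|\phi_{s,t}^{\pm1}-\id\|_{C^N}+|A_{s,t}^{\pm1}-\Id|_{\alpha,N}+|\cP^{\phi_{s,t}}-\cP|_{\alpha,N}\le C(|t-s|\wedge1)^\gamma
\end{align}
for all $0\le s\le t<\infty$, with the same constant for all $L$-drivers. In particular $S_{s,t}^{\pm1}$ is uniformly bounded on $C^r$ for each $r\in\cI_\alpha$.

A field $u$ on a time interval starting at $s$ is \emph{admissible} if $t\mapsto S_{s,t}^{-1}u(t)$ is $C^1$ with values in the smooth divergence-free fields. For such $u$ we define
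\begin{align*}
\cD u\coloneqq S_{s,t}\partial_t(S_{s,t}^{-1}u),\qquad F[u]\coloneqq\cD u+\cP\dvg(u\otimes u).
\end{align*}
These notions are unchanged if $s$ is replaced by an earlier time. We have $\cD(\chi u)=\chi'u+\chi\cD u$ for scalar $\chi=\chi(t)$, and Proposition \ref{prop:S} gives
\begin{align}\label{eq:balance}
\frac d{dt}\|u\|_{L^2}^2=2\langle u,F[u]\rangle,\qquad\frac d{dt}\int_{\T^3}u=\int_{\T^3}F[u].
\end{align}
The \emph{defect} $F[u]$ plays the role of the divergence of the Reynolds stress.

\subsection{Main proposition}
Let $0<\beta<\beta'<1/3$. Choose $b>1$ close to $1$, and then $\alpha\in(0,\beta)$ small, so that
\begin{align}
(b-1)(1-\beta-2\beta b)&>3\alpha(1+b),\label{eq:P1}\\
\gamma(1-\beta)&>2\beta b(b-1)+3\alpha b,\label{eq:P2}\\
1+\beta'-\alpha&>b\,(1+\beta(2b-1)+4\alpha).\label{eq:P3}
\end{align}
The restriction $\beta<1/3$ comes from \eqref{eq:P1}. Given $a>1$ and $\ue>0$, set
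\begin{gather*}
\lambda_n=a^{b^n},\qquad\delta_n=\ue\,(\lambda_1/\lambda_n)^{2\beta},\qquad\Lambda_n=\delta_n^{1/2}\lambda_n^{1+2\alpha},\qquad\tau_n=\Lambda_n^{-1}\lambda_n^{-\alpha},\\
\ell_n=\delta_{n+1}^{1/2}\tau_n,\qquad d_n=\Lambda_n\ell_n^2=\tau_n\delta_{n+1}\lambda_n^{-\alpha},\qquad T_0=0,\quad T_{n+1}=T_n+2\tau_n.
\end{gather*}
The data of the iteration are an $L$-driver, a divergence-free field $\uin$ and a profile $e$ such that, for given $K\ge2$ and $M\ge0$,
\begin{align}\label{eq:data}
\|\uin\|_{\beta'}\le M,\qquad e\ge\ue,\qquad\|e\|_{C^1}\le K\ue.
\end{align}

\begin{prop}\label{prop:it}
There are $a_0$ and $C$, depending only on $L,K,M$, the exponents and the $\sigma_k$, with the following property. Let $a\ge a_0$ and $\ue\ge\lambda_1^{-2\beta}$, and assume \eqref{eq:data}. Let $u_n$ be admissible on $[0,\infty)$, with the same mean as $\uin$ at all times, and suppose that
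\begin{gather}
\|u_n\|_{1+\alpha}\le\Lambda_n,\label{eq:I1}\\
\|F[u_n]\|_{\alpha-1}\le\delta_{n+1}\lambda_n^{-\alpha},\label{eq:I2}\\
\|u_n(0)-\uin\|_{\alpha-1}\le d_n,\label{eq:I3}\\
\tfrac12\delta_{n+1}\le e(t)-\|u_n(t)\|_{L^2}^2\le K\delta_{n+1}\qquad\forall t\ge T_n.\label{eq:I4}
\end{gather}
Then there is $u_{n+1}$ with the same properties at level $n+1$, and
\begin{align}\label{eq:incr}
\|u_{n+1}-u_n\|_\alpha\le C\delta_{n+1}^{1/2}\lambda_{n+1}^\alpha.
\end{align}
The construction is causal: $u_{n+1}(t)$ is a measurable function of $\uin$ and of the restrictions to $[0,t]$ of $u_n$, $e$ and the driver.
\end{prop}

From now on, implicit constants may depend on the same quantities as $a_0$ and on the order of the norm being estimated. They never depend on $a$, $n$ or $\ue$. We write $X\ll Y$ if $X/Y\to0$ as $a\to\infty$, uniformly in $n$ and in $\ue\ge\lambda_1^{-2\beta}$. With $\Theta=\ue\lambda_1^{2\beta}\ge1$ one computes
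\begin{align}\label{eq:explicit}
\ell_n=\lambda_n^{-1-\beta(b-1)-3\alpha},\qquad\tau_n=\Theta^{-1/2}\lambda_n^{-1+\beta-3\alpha},\qquad d_n=\Theta^{1/2}\lambda_n^{-1-\beta(2b-1)-4\alpha}.
\end{align}
Hence \eqref{eq:P3} implies
\begin{align}\label{eq:datumgain}
M\ell_n^{1+\beta'-\alpha}\ll d_{n+1}\le d_n.
\end{align}

\begin{cor}\label{cor:path}
Fix $0<\vartheta<\beta'<1/3$, $\varepsilon>0$ and $L,K,M$. There is $E\ge0$, equal to $0$ if $M=0$, such that the following holds. For $\ue>E$, any data satisfying \eqref{eq:data} and any $L$-driver, there is a divergence-free $u\in C([0,\infty),C^\vartheta)$ with
\begin{align}\label{eq:milddriver}
S_{0,t}^{-1}u(t)=\uin-\int_0^tS_{0,s}^{-1}\cP\dvg(u\otimes u)\,ds,\qquad\|u(t)\|_{L^2}^2=e(t)\quad\forall t\ge\varepsilon.
\end{align}
The field $u$ depends causally on the data, and $\sup_t\|u(t)\|_\vartheta$ is bounded in terms of $\ue$ and the fixed parameters.
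\end{cor}
\begin{proof}
Choose $\beta\in(\vartheta,\beta')$, and $b,\alpha$ as above with $\alpha<\min(\vartheta,\beta-\vartheta)$. Take $a\ge a_0$ so large that $2\sum_n\lambda_n^{-1+\beta}\le\varepsilon$. By \eqref{eq:explicit} this gives $T_n\le\varepsilon$ for all $n$.

Start from $u_0(t)=S_{0,t}J_{\ell_0}\uin$. For large $a$, \eqref{eq:I1} and \eqref{eq:I3} follow from \eqref{eq:moll} and \eqref{eq:datumgain}. Since $\cD u_0=0$, we also have $\|F[u_0]\|_{\alpha-1}+2\|u_0\|_{L^2}^2\le C_0M^2$. As $\delta_1=\ue$, conditions \eqref{eq:I2} and \eqref{eq:I4} hold provided $\ue\ge C_0a^\alpha M^2$. If $M>0$, we fix $a$ and put $E=\max(1,C_0a^\alpha M^2)$. If $M=0$, we put $E=0$ and enlarge $a$ until $\ue\ge\lambda_1^{-2\beta}$.

Proposition \ref{prop:it} now produces a sequence $u_n$. Interpolation between \eqref{eq:incr} and \eqref{eq:I1} gives
\begin{align*}
\|u_{n+1}-u_n\|_\vartheta\lesssim\delta_{n+1}^{1/2}\lambda_{n+1}^{\vartheta+\alpha}=\Theta^{1/2}\lambda_{n+1}^{\vartheta+\alpha-\beta},
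\end{align*}
which is summable. So $u_n$ converges to some $u$ in $C^\vartheta$, uniformly in time. By \eqref{eq:I2} and \eqref{eq:I3} we may pass to the limit in $C^{\alpha-1}$ in
\begin{align*}
S_{0,t}^{-1}u_n(t)=u_n(0)+\int_0^tS_{0,s}^{-1}\big(F[u_n]-\cP\dvg(u_n\otimes u_n)\big)ds.
\end{align*}
The energy identity follows from \eqref{eq:I4}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:nonuniq} and \ref{thm:cauchy}]
Fix exponents $1/3>\vartheta_0>\vartheta_1>\dots>\vartheta$, with $\vartheta_0<\vartheta'$ in the case of Theorem \ref{thm:cauchy}.

\emph{Step 1: up to time $\ft$}. For Theorem \ref{thm:main}, extend $e$ to $[-1,0]$ by $e(t)=e(0)+e'(0)\,\nu\tanh(t/\nu)$, with $\nu>0$ so small that the extension stays positive. Apply Corollary \ref{cor:path} with exponent $\vartheta_0$, $\uin=0$, $M=0$, $\varepsilon=1$, the profile $e(\cdot-1)$, and the $L_0$-driver with $t_*=-1$. After shifting time back we have a solution of \eqref{eq:mild} on $[0,\ft]$ with energy $e$. Its value at time $0$ is deterministic, because the driver is trivial at negative times.

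For Theorem \ref{thm:cauchy}, apply the corollary with $t_*=0$, the given datum, and the profile $ce$. The constant $K$ does not depend on $c$, so every $c>E/\inf e$ is allowed.

\emph{Step 2: continuation}. Let $j\geq1$ and $L=L_0+j$. Suppose that $u$ has been defined on $[0,\ft_{L-1}]$, with a deterministic bound $M_j>0$ in $C^{\vartheta_{j-1}}$. Apply Corollary \ref{cor:path} with exponents $\vartheta_j<\beta'=\vartheta_{j-1}$, the datum $u(\ft_{L-1})$, the $L$-driver with $t_*=\ft_{L-1}$, and a large deterministic constant as profile. This extends $u$ to $[0,\ft_L]$, with a deterministic bound in $C^{\vartheta_j}$. Since $S_{s,t}=S(t)S(s)^{-1}$, the extension solves \eqref{eq:mild}.

By causality the new piece, as a function of $t-\ft_{L-1}$, is a continuous process adapted to $\{\mathcal F_{\ft_{L-1}+s}\}_{s\ge0}$. Hence the concatenation is adapted. As $\ft_L\uparrow\infty$, we obtain a global adapted solution of \eqref{eq:mild} with paths in $C([0,\infty),C^\vartheta)$. It solves \eqref{eq:euler} by Proposition \ref{prop:ito}.

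\emph{Step 3: regularity in time}. On $[0,\ft_{L_0+j}]$ the field $v=S^{-1}u$ is bounded in $C^{\vartheta_j}$. By \eqref{eq:mild} it is Lipschitz in time with values in $C^{\vartheta_j-1}$. By interpolation it is $\vartheta$-H\"older in time with values in $C^{\vartheta_j-\vartheta}$. Since $A$ is $\gamma$-H\"older in $\cA$ and $\gamma>\vartheta$, the same holds for $u\circ\phi=Av$. So $u$ is of class $\vartheta$.

\emph{Step 4: two profiles}. In the setting of Theorem \ref{thm:nonuniq}, use the same $\nu$, $\ue$ and $K$ for both profiles. Then all deterministic parameters above coincide, and by causality the solutions agree on $[0,T'\wedge\ft]$. If $\ft<T'$, their continuations agree as well, since Step 2 does not involve $e$.
\end{proof}

\begin{rmk}
The pressure $p$ of these solutions belongs to $C([0,\infty),C^{2\vartheta})$, by the bound $\|\Delta^{-1}\dvg\dvg(u\otimes u)\|_{2\vartheta}\lesssim\|u\|_\vartheta^2$ for divergence-free fields \cite{CDR}. Step 3 and Lemma \ref{lem:conj}, applied to $\Delta^{-1}\dvg\dvg$, also give $p\circ\phi\in C^\vartheta_{loc}([0,\infty),C(\T^3))$.
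\end{rmk}

\section{Convex integration scheme}

In this section and the next two, an $L$-driver is fixed and all arguments are deterministic.

\subsection{The nonlinearity in the moving frame}
The next lemma makes two comparisons with the noiseless case. The first one loses no derivative, and the second one gains a small factor.

\begin{lem}\label{lem:frame}
Write $S,A,\phi$ for $S_{s,t},A_{s,t},\phi_{s,t}$. Let $U$ be smooth and divergence-free, and put $V=\phi^*U$ and $Z=[A^{-1}\cP^\phi,V\cdot\nabla]A$. Then $\|Zf\|_r\lesssim\cM_r(U,f)$ for $r\in\cI_\alpha$. For smooth divergence-free $f$,
\begin{gather}
S^{-1}\cP(U\cdot\nabla Sf)=V\cdot\nabla f+Zf,\label{eq:frame1}\\
\|\cP\dvg(Sf\otimes Sf)-S\cP\dvg(f\otimes f)\|_{\alpha-1}\lesssim|t-s|^\gamma\|f\|_\alpha^2.\label{eq:frame2}
\end{gather}
\end{lem}
\begin{proof}
The field $V$ is divergence-free and $\|V\|_r\lesssim\|U\|_r$ for $r>0$. So the bound on $Z$ follows from \eqref{eq:driver}. Since $S=\cC_\phi^{-1}A$, the left side of \eqref{eq:frame1} equals $A^{-1}\cP^\phi(V\cdot\nabla Af)$. Commuting $A^{-1}\cP^\phi$ with $V\cdot\nabla$ and using $A^{-1}\cP^\phi Af=S^{-1}\cP Sf=f$, we get \eqref{eq:frame1}.

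For $U=Sf$ we have $V=(\nabla\phi)^{-1}Af$, and the same formula reads
\begin{align*}
S^{-1}\cP\dvg(Sf\otimes Sf)=A^{-1}\cP^\phi\dvg\big(Af\otimes(\nabla\phi)^{-1}Af\big).
\end{align*}
Replace in turn $A^{\pm1}$ and $(\nabla\phi)^{-1}$ by $\Id$, and $\cP^\phi$ by $\cP$. By \eqref{eq:driver}, each replacement costs $C|t-s|^\gamma\|f\|_\alpha^2$ in $C^{\alpha-1}$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $U,g\in C([s,s'],C^\infty)$ be divergence-free. For every smooth divergence-free $y(s)$, the equation $\cD y+\cP(U\cdot\nabla y)=g$ has a unique admissible solution. If $(s'-s)\sup_t\|U\|_{1+\alpha}\le1$, then for $r\in\cI_\alpha$
\begin{align*}
\|y(t)\|_r\lesssim\|y(s)\|_r+\int_s^t\big(\|g\|_r+\mathbf 1_{\{r>1+\alpha\}}\|U\|_r\|y\|_{1+\alpha}\big).
\end{align*}
\end{lem}
\begin{proof}
By \eqref{eq:frame1}, the equation for $f=S_{s,t}^{-1}y$ is $\partial_tf+V\cdot\nabla f+Zf=S_{s,t}^{-1}g$. The estimate, and with it uniqueness, follows from the transport estimate \eqref{eq:transport} and Gr\"onwall's lemma.

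For existence, let $\tilde Z=Z\cP+[\cQ,V\cdot\nabla]\cQ$. This operator is bounded on each $C^r$, $r\in\cI_\alpha$. Hence $\partial_tf+V\cdot\nabla f+\tilde Zf=S_{s,t}^{-1}g$ has a solution in $C^1([s,s'],C^\infty)$, obtained by iterating Duhamel's formula for the transport equation. Now
\begin{align*}
V\cdot\nabla f+\tilde Zf=(V\cdot\nabla+Z)\cP f+\cQ(V\cdot\nabla\cQ f),
\end{align*}
and the first term on the right is divergence-free by \eqref{eq:frame1}. Applying $\cP$, we see that $\cP f$ solves the original equation.
\end{proof}

\begin{lem}\label{lem:local}
There is $c>0$ with the following property. If $f$ is smooth and divergence-free and $(s'-s)\|f\|_{1+\alpha}\le c$, then there is a unique admissible $u$ on $[s,s']$ with $F[u]=0$ and $u(s)=f$. It satisfies $\|u\|_{N+\alpha}\lesssim\|f\|_{N+\alpha}$ for all $N\ge1$.
\end{lem}
\begin{proof}
Let $z_0=S_{s,t}f$, and let $z_{m+1}$ solve $\cD z_{m+1}+\cP(z_m\cdot\nabla z_{m+1})=0$ with $z_{m+1}(s)=f$. For small $c$, Lemma \ref{lem:linear} gives by induction $\|z_m\|_{1+\alpha}\le C\|f\|_{1+\alpha}$. For $r>1+\alpha$ it then gives
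\begin{align*}
\|z_{m+1}(t)\|_r\le C_r\|f\|_r+C_r\|f\|_{1+\alpha}\int_s^t\|z_m\|_r,
\end{align*}
so that $\|z_m\|_r\le C_re^{cC_r}\|f\|_r$. The difference $z_{m+2}-z_{m+1}$ solves the linear equation with $U=z_{m+1}$ and $g=-\cP((z_{m+1}-z_m)\cdot\nabla z_{m+1})$. Therefore
\begin{align*}
\|(z_{m+2}-z_{m+1})(t)\|_\alpha\lesssim\|f\|_{1+\alpha}\int_s^t\|z_{m+1}-z_m\|_\alpha.
\end{align*}
So $z_m$ converges in $C^\alpha$, and by interpolation in every $C^r$, to a solution. The same difference estimate gives uniqueness.
\end{proof}

\subsection{Choice of parameters}
We now fix $n$ and $u_n$ as in Proposition \ref{prop:it}. We drop the index from $\lambda_n,\Lambda_n,\tau_n,\ell_n,d_n$, and write
\begin{align*}
\delta=\delta_{n+1},\qquad\mu=\lceil\lambda_{n+1}\rceil,\qquad\epsilon=(\mu\ell)^{-1}+\tau^\gamma.
\end{align*}
By definition,
\begin{align}\label{eq:rel}
\tau\Lambda=\lambda^{-\alpha},\qquad\Lambda\ell=\delta^{1/2}\lambda^{-\alpha},\qquad d/\tau=\delta\lambda^{-\alpha},\qquad\tau^{-1}=\delta^{1/2}\ell^{-1}.
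\end{align}
By \eqref{eq:explicit}, $(\mu\ell)^{-1}\le\lambda^{-(b-1)(1-\beta)+3\alpha}$ and $\tau\le\lambda^{-1+\beta}$. Since $\delta_{n+2}/\delta=\lambda^{-2\beta b(b-1)}$, conditions \eqref{eq:P1} and \eqref{eq:P2} give
\begin{align}\label{eq:gain}
\delta\mu^{2\alpha}\epsilon\ll\delta_{n+2}\lambda_{n+1}^{-\alpha}.
\end{align}
By \eqref{eq:P1} the ratio $\delta_{n+1}/\tau_n$ increases with $n$, and $\tau_0\le1$. Hence $|e'|\le K\delta_1\le K\delta/\tau$.

\subsection{Gluing}
Put $t_i=i\tau$. Let $u^{(i)}$ be the solution of $F[u^{(i)}]=0$ on $[t_i,t_{i+2}]$ with
\begin{align*}
u^{(0)}(0)=J_\ell\uin,\qquad u^{(i)}(t_i)=J_\ell u_n(t_i)\quad(i\ge1).
\end{align*}
By \eqref{eq:moll}, \eqref{eq:I1}, \eqref{eq:I3} and \eqref{eq:datumgain}, these data have $C^{N+\alpha}$ norm $\lesssim\Lambda\ell^{1-N}$ for $N\ge1$, and their distance from $u_n(t_i)$ in $C^{\alpha-1}$ is $\lesssim d$. Since $\tau\Lambda\ll1$, Lemma \ref{lem:local} applies.

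The difference $y=u^{(i)}-u_n$ solves $\cD y+\cP(u^{(i)}\cdot\nabla y)=-\cP(y\cdot\nabla u_n)-F[u_n]$. Lemma \ref{lem:linear}, the product estimate \eqref{eq:product} and \eqref{eq:I2} give
\begin{align*}
\sup\|y\|_{\alpha-1}\lesssim d+\tau\Lambda\sup\|y\|_{\alpha-1}+\tau\delta\lambda^{-\alpha}.
\end{align*}
We absorb the middle term and obtain
\begin{align}\label{eq:ui}
\|u^{(i)}-u_n\|_{\alpha-1}\lesssim d=\Lambda\ell^2,\qquad\|u^{(i)}\|_{N+\alpha}\lesssim\Lambda\ell^{1-N}\quad(N\ge1).
\end{align}

Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,2/5]$ and to $1$ on $[3/5,\infty)$, and let $\chi_i(t)=\chi(t/\tau-i)$. Define $\bar u=u^{(0)}$ on $[0,t_1]$ and, for $i\ge1$,
\begin{align*}
\bar u=\chi_iu^{(i)}+(1-\chi_i)u^{(i-1)},\qquad y_i=u^{(i)}-u^{(i-1)}\qquad\text{on }[t_i,t_{i+1}].
\end{align*}
Then $\bar u$ is admissible. By \eqref{eq:balance} it has the mean of $\uin$, and $y_i$ has mean zero. From \eqref{eq:ui} and interpolation we get
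\begin{gather}
\|\bar u\|_{N+\alpha}\lesssim\Lambda\ell^{1-N}\quad(N\ge1),\qquad\|y_i\|_{N+\alpha}\lesssim\Lambda\ell^{1-N}\quad(N\ge-1),\label{eq:ubar}\\
\|\bar u-u_n\|_{\alpha-1}\lesssim d,\qquad\|\bar u-u_n\|_\alpha\lesssim\Lambda\ell\le\delta^{1/2}.\label{eq:ubardiff}
\end{gather}
The defect $\bar F=F[\bar u]$ vanishes on $[0,t_1]$, and on $[t_i,t_{i+1}]$ it is
\begin{align}\label{eq:Fbar}
\bar F=\chi_i'y_i-\chi_i(1-\chi_i)\cP\dvg(y_i\otimes y_i).
\end{align}
Thus $\|\bar F\|_{\alpha-1}\lesssim\delta\lambda^{-\alpha}$. Using \eqref{eq:dual} and \eqref{eq:balance} we deduce
\begin{align}\label{eq:ubarenergy}
\big|\|\bar u\|_{L^2}^2-\|u_n\|_{L^2}^2\big|\lesssim d\Lambda=\delta\lambda^{-2\alpha},\qquad\Big|\frac d{dt}\|\bar u\|_{L^2}^2\Big|\lesssim\Lambda\delta\lambda^{-\alpha}\le\delta/\tau.
\end{align}

\subsection{The Reynolds stress in the moving frame}
For $i\ge1$ and $t\in[t_{i-1},t_{i+2}]$, let $\phi_i,S_i,A_i$ be the driver from time $t_{i-1}$ to time $t$. Put $V_i=\phi_i^*\bar u$ and $D_i=\partial_t+V_i\cdot\nabla$. The field $V_i$ satisfies the bounds \eqref{eq:ubar} for $\bar u$. By \eqref{eq:frame1}, for divergence-free $f$,
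\begin{align}\label{eq:material}
\cD(S_if)+\cP(\bar u\cdot\nabla S_if)=S_i(D_if+Z_if),\qquad\|Z_if\|_r\lesssim\cM_r(\bar u,f).
\end{align}

For fixed $i$ and $\kappa>0$, we write $f=\cO(\kappa)$ if
\begin{align*}
\|f\|_{N+\alpha}+\tau\|D_if\|_{N+\alpha}\lesssim\kappa\ell^{-N}\qquad\forall N\ge0.
\end{align*}
Only finitely many values of $N$, depending on the exponents, will be used. The usual tame estimates give three rules.
\begin{itemize}
\item $\cO(\kappa)\cO(\kappa')=\cO(\kappa\kappa')$.
\item If $f=\cO(1)$ takes values in a fixed compact convex set on which $\Gamma$ is smooth, then $\Gamma(f)=\cO(1)$.
\item If $f=\cO(\kappa)$, then $\nabla f=\cO(\kappa/\ell)$. This uses $D_i\partial_jf=\partial_jD_if-\partial_jV_i\cdot\nabla f$ and $\|\nabla V_i\|_{N+\alpha}\lesssim\tau^{-1}\ell^{-N}$.
\end{itemize}

Let $\cR$ be the inverse divergence of \cite[Definition 4.2]{DLS}. It is a Fourier multiplier of order $-1$. The matrix $\cR f$ is symmetric, trace-free and of mean zero, and $\dvg\cR f=f$ when $f$ has mean zero. With $Y_i=S_i^{-1}y_i$ define
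\begin{align*}
R_i\coloneqq\chi_i'\cR Y_i-\chi_i(1-\chi_i)\big(Y_i\otimes Y_i-\tfrac13|Y_i|^2\Id\big),
\end{align*}
extended by zero outside $[t_i,t_{i+1}]$. Unlike $\bar F$, this tensor is $C^1$ in time.

\begin{lem}\label{lem:stress}
We have $R_i=\cO(\delta\lambda^{-\alpha})$ and $\|\bar F-\sum_iS_i\cP\dvg R_i\|_{\alpha-1}\lesssim\tau^\gamma\delta$.
\end{lem}
\begin{proof}
The field $Y_i$ is divergence-free with mean zero, and $\|Y_i\|_\alpha\lesssim\delta^{1/2}$. So the second claim follows from \eqref{eq:Fbar} and \eqref{eq:frame2}.

We drop the index $i$ where possible. Subtract the equations for $u^{(i)}$ and $u^{(i-1)}$, and use $u^{(i)}=\bar u+(1-\chi_i)y$ and \eqref{eq:material}. This gives
\begin{align*}
DY=-ZY-S^{-1}\cP\big(y\cdot\nabla(u^{(i-1)}+(1-\chi_i)y)\big).
\end{align*}
By \eqref{eq:ui} and \eqref{eq:ubar}, together with \eqref{eq:product} when $N=-1$,
\begin{align}\label{eq:Y}
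\|Y\|_{N+\alpha}+\Lambda^{-1}\|DY\|_{N+\alpha}\lesssim\Lambda\ell^{1-N}\qquad(N\ge-1).
\end{align}
In particular $Y=\cO(\Lambda\ell)$ on $[t_i,t_{i+1}]$, and the quadratic part of $R_i$ is $\cO(\delta\lambda^{-2\alpha})$.

Let $z=\cR Y$. Then $\|z\|_{N+\alpha}\lesssim\Lambda\ell^{2-N}$ for $N\ge0$. Moreover $Dz$ has mean zero and
\begin{align*}
\partial_jDz=\partial_j\cR\,DY+[V\cdot\nabla,\partial_j\cR]Y+\dvg(z\otimes\partial_jV).
\end{align*}
The rows of $\partial_j\cR$ belong to $\Psi^0\subset\cA$. By \eqref{eq:Y}, each of the three terms is $\lesssim\Lambda^2\ell^{2-N}$ in $C^{N-1+\alpha}$. Hence $z=\cO(\Lambda\ell^2)$, and $\chi_i'z=\cO(d/\tau)=\cO(\delta\lambda^{-\alpha})$.
\end{proof}

\subsection{Mikado flows}
We use a finite family of the flows of \cite{DS}. Let $\Xi=\{\mathbf e_j\pm\mathbf e_l:j<l\}$. The six matrices $\xi\otimes\xi$, $\xi\in\Xi$, form a basis of the symmetric matrices, and their sum is $4\,\Id$. So there are smooth functions $\Gamma_\xi$ on a closed ball around $\Id$ such that
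\begin{align*}
R=\sum_{\xi\in\Xi}\Gamma_\xi(R)^2\,\xi\otimes\xi.
\end{align*}
Choose six disjoint closed lines in $\T^3$ with these directions. In thin tubes around them choose smooth functions $g_\xi$ with disjoint supports, such that $\xi\cdot\nabla g_\xi=0$ and both $g_\xi$ and $g_\xi^2-1$ have mean zero. Then $g_\xi\xi=\curl\Omega_\xi$ for a smooth $\Omega_\xi$ of mean zero.

Let $\Phi_i$ solve $D_i\Phi_i=0$ with $\Phi_i(t_{i-1})=\id$. It is a volume preserving diffeomorphism, and $D_i\nabla\Phi_i=-\nabla\Phi_i\nabla V_i$. The transport estimate \eqref{eq:transport}, Gr\"onwall's lemma and $\tau\Lambda=\lambda^{-\alpha}$ give
\begin{align}\label{eq:Phi}
\nabla\Phi_i-\Id=\cO(\lambda^{-\alpha}).
\end{align}

\subsection{The energy pumping term}
The following cutoffs are a variant of those in \cite{BDSV}. All functions chosen here are smooth with values in $[0,1]$. Let $\zeta$ be supported in $(1/3,2/3)$ and equal to $1$ on $[2/5,3/5]$. Let $\bar\zeta$ be supported in $(-1/3,4/3)$ and equal to $1$ on $[0,1]$. Let $\varphi_0,\varphi_1$ be non-zero functions on $\T^3$ with disjoint supports. For $i\ge1$ set
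\begin{align*}
\eta_i(x,t)=\zeta(\theta)+(1-\zeta(\theta))\bar\zeta(\theta)\,\varphi_{i\bmod2}(x),\qquad\theta=t/\tau-i.
\end{align*}
Since $\|V_i\|_{N+\alpha}\lesssim\tau^{-1}\ell^{-N}$, we have $\eta_i=\cO(1)$. The remaining properties can be read off from the formula.
\begin{itemize}
\item[(a)] $\eta_i=1$ on the support of $R_i$, and $\eta_i=0$ for $t\le2\tau/3$.
\item[(b)] At a given time at most two of the $\eta_i$ are non-zero. If two are, their indices are consecutive, and one is a multiple of $\varphi_0$ and the other of $\varphi_1$.
\item[(c)] For $t\ge\tau$, the function $\Sigma(t)=\sum_i\int\eta_i^2dx$ satisfies $\Sigma\simeq1$ and $|\Sigma'|\lesssim\tau^{-1}$.
\end{itemize}
Let $\chi_*(t)=\chi((t-T_n)/\tau-1)$, which vanishes for $t\le T_n+\tau$ and equals $1$ for $t\ge T_{n+1}$. Define
\begin{align}\label{eq:rho}
\rho(t)\coloneqq(1-\chi_*(t))\,\delta+\chi_*(t)\,\frac{e(t)-\delta_{n+2}-\|\bar u(t)\|_{L^2}^2}{3\Sigma(t)}.
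\end{align}
By \eqref{eq:I4}, \eqref{eq:ubarenergy} and $\delta_{n+2}\ll\delta$, the numerator lies in $[\delta/4,(K+1)\delta]$ for $t\ge T_n$. Its derivative is $\lesssim\delta/\tau$. Hence $\rho\simeq\delta$ and $|\rho'|\lesssim\delta/\tau$.

\subsection{The perturbation}
By Lemma \ref{lem:stress} and \eqref{eq:Phi}, for large $a$ the amplitudes
\begin{align*}
a_{i,\xi}\coloneqq\eta_i\,\rho^{1/2}\,\Gamma_\xi\big(\nabla\Phi_i(\Id-R_i/\rho)\nabla\Phi_i^T\big)
\end{align*}
are well defined, and $a_{i,\xi}=\cO(\delta^{1/2})$. Put $\xi_i=(\nabla\Phi_i)^{-1}\xi=\cO(1)$. By (a),
\begin{align}\label{eq:cancel}
\sum_\xi a_{i,\xi}^2\,\xi_i\otimes\xi_i=\eta_i^2\rho\,\Id-R_i.
\end{align}
Define
\begin{align*}
W_i\coloneqq\frac1\mu\curl\sum_\xi a_{i,\xi}\nabla\Phi_i^T\Omega_\xi(\mu\Phi_i).
\end{align*}
Since $\det\nabla\Phi_i=1$, we have $\curl(\nabla\Phi_i^T\Omega_\xi(\mu\Phi_i))=\mu\,\xi_i\,g_\xi(\mu\Phi_i)$. Therefore $W_i=W_i^o+W_i^c$, where
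\begin{align*}
W_i^o=\sum_\xi a_{i,\xi}\,\xi_i\,g_\xi(\mu\Phi_i),\qquad W_i^c=\frac1\mu\sum_\xi\nabla a_{i,\xi}\times\big(\nabla\Phi_i^T\Omega_\xi(\mu\Phi_i)\big).
\end{align*}
The field $W_i$ is divergence-free, has mean zero, is $C^1$ in time and is supported in the support of $\eta_i$. So $w_i\coloneqq S_iW_i$, extended by zero in time, is admissible and has mean zero. We set
\begin{align*}
u_{n+1}\coloneqq\bar u+w,\qquad w\coloneqq\sum_{i\ge1}w_i.
\end{align*}
By \eqref{eq:material}, the new defect is
\begin{align}\label{eq:decomp}
F[u_{n+1}]&=\underbrace{\sum_iS_i(D_iW_i+Z_iW_i)+\cP(w\cdot\nabla\bar u)}_{\text{transport error }F^{trans}}
+\underbrace{\sum_iS_i\cP\dvg(R_i+W_i\otimes W_i)}_{\text{oscillation error }F^{osc}}\\
&\quad+\underbrace{\bar F+\cP\dvg(w\otimes w)-\sum_iS_i\cP\dvg(R_i+W_i\otimes W_i)}_{\text{flow error }F^{flow}}.\nonumber
\end{align}

\section{Iterative estimates}

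We begin with the form of the stationary phase lemma of \cite{DLS,DS} that we need.

\begin{lem}\label{lem:phase}
Let $g$ be a fixed smooth function on $\T^3$, and suppose that $\|f\|_{N+\alpha}\lesssim\kappa\ell^{-N}$ for all $N\geq0$. Then $\|f\,g(\mu\Phi_i)\|_r\lesssim\kappa\mu^r$ for $r=\alpha$ and $r=1+\alpha$. If $g$ has mean zero, the same holds for $r=\alpha-1$.
\end{lem}
\begin{proof}
The cases $r>0$ follow from \eqref{eq:Phi}, the product rule and $\ell^{-1}\le\mu$. If $g$ has mean zero, let $\mathbf g=\nabla\Delta^{-1}g$. As $\Phi_i$ preserves volume, $\mu\,g(\mu\Phi_i)=\dvg((\nabla\Phi_i)^{-1}\mathbf g(\mu\Phi_i))$. Thus
\begin{align*}
f\,g(\mu\Phi_i)=\frac1\mu\dvg\big(f(\nabla\Phi_i)^{-1}\mathbf g(\mu\Phi_i)\big)-\frac1\mu\nabla f\cdot(\nabla\Phi_i)^{-1}\mathbf g(\mu\Phi_i).
\end{align*}
The first term is $\lesssim\kappa\mu^{\alpha-1}$ in $C^{\alpha-1}$. The second is a sum of terms of the original form, with profiles of mean zero and with $\kappa$ replaced by $\kappa/(\mu\ell)$. After $m$ repetitions the remainder is $\lesssim\kappa(\mu\ell)^{-m}\mu^\alpha$ in $C^\alpha$. By \eqref{eq:P1}, $\mu\ell$ is at least a fixed positive power of $\lambda$. So we can fix $m$, depending only on the exponents, with $(\mu\ell)^{-m}\lesssim\mu^{-1}$.
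\end{proof}

The components of $W_i^o$ and $W_i^c$ are finite sums of terms $f\,g(\mu\Phi_i)$ with $g$ of mean zero. For $W^o_i$ we have $f=\cO(\delta^{1/2})$, and for $W^c_i$ we have $f=\cO(\delta^{1/2}(\mu\ell)^{-1})$. Moreover $D_i(f\,g(\mu\Phi_i))=(D_if)\,g(\mu\Phi_i)$. Lemma \ref{lem:phase} therefore gives
\begin{gather}
\|W_i\|_r+\|W^o_i\|_r+\|w\|_r\lesssim\delta^{1/2}\mu^r,\qquad r\in\{\alpha-1,\alpha,1+\alpha\},\label{eq:W}\\
\|W_i^c\|_\alpha\lesssim\delta^{1/2}\mu^\alpha(\mu\ell)^{-1},\qquad\|D_iW_i\|_{\alpha-1}\lesssim\tau^{-1}\delta^{1/2}\mu^{\alpha-1}.\label{eq:Wc}
\end{gather}

\subsection{Estimate on the transport error}
\begin{prop}\label{prop:trans}
$\|F^{trans}\|_{\alpha-1}\lesssim\delta\mu^{2\alpha}\epsilon$.
\end{prop}
\begin{proof}
By \eqref{eq:material} and \eqref{eq:product}, the terms $Z_iW_i$ and $w\cdot\nabla\bar u$ are $\lesssim\Lambda\delta^{1/2}\mu^{\alpha-1}$ in $C^{\alpha-1}$. Together with \eqref{eq:Wc} and $\Lambda\le\tau^{-1}$, this bounds the error by $C\tau^{-1}\delta^{1/2}\mu^{\alpha-1}$. By \eqref{eq:rel} the last quantity equals $C\delta\mu^\alpha(\mu\ell)^{-1}$.
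\end{proof}

\subsection{Estimate on the oscillation error}
The $g_\xi$ have disjoint supports, so \eqref{eq:cancel} yields
\begin{align}\label{eq:WW}
R_i+W_i\otimes W_i=\eta_i^2\rho\,\Id+\sum_\xi a_{i,\xi}^2\,\xi_i\otimes\xi_i\,(g_\xi^2-1)(\mu\Phi_i)+E_i,
\end{align}
where $E_i=W_i\otimes W_i-W_i^o\otimes W_i^o$. By \eqref{eq:W} and \eqref{eq:Wc}, $\|E_i\|_\alpha\lesssim\delta\mu^{2\alpha}(\mu\ell)^{-1}$.

\begin{prop}\label{prop:osc}
$\|F^{osc}\|_{\alpha-1}\lesssim\delta\mu^{2\alpha}\epsilon$.
\end{prop}
\begin{proof}
The operator $\cP\dvg$ annihilates the first term of \eqref{eq:WW}, and the contribution of $E_i$ has the stated size. We have $\xi_i\cdot\nabla[g_\xi(\mu\Phi_i)]=\mu(\xi\cdot\nabla g_\xi)(\mu\Phi_i)=0$. Hence the divergence of the middle term is
\begin{align*}
\sum_\xi\dvg(a_{i,\xi}^2\,\xi_i\otimes\xi_i)\,(g_\xi^2-1)(\mu\Phi_i).
\end{align*}
The amplitudes here are $\cO(\delta/\ell)$. By Lemma \ref{lem:phase}, the sum is $\lesssim\delta\ell^{-1}\mu^{\alpha-1}$ in $C^{\alpha-1}$.
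\end{proof}

\subsection{Estimate on the flow error}
The operators $S_i$ are not local, so the fields $w_i$ need not have disjoint supports. They nevertheless interact weakly.

\begin{prop}\label{prop:flow}
For $i\ne j$ we have $\|w_i\otimes w_j\|_\alpha\lesssim\tau^\gamma\delta\mu^{2\alpha}$. Moreover, $\|F^{flow}\|_{\alpha-1}\lesssim\delta\mu^{2\alpha}\epsilon$.
\end{prop}
\begin{proof}
We have $w_i=(A_iW_i)\circ\phi_i^{-1}$, so \eqref{eq:driver} and \eqref{eq:W} give
\begin{align*}
\|w_i-W_i\circ\phi_i^{-1}\|_\alpha\lesssim\tau^\gamma\delta^{1/2}\mu^\alpha.
\end{align*}
Suppose that $W_i$ and $W_j$ are both non-zero at some time. By (b), their supports are at a fixed positive distance from each other. The maps $\phi_i,\phi_j$ move points by at most $C\tau^\gamma\ll1$. So $W_i\circ\phi_i^{-1}$ and $W_j\circ\phi_j^{-1}$ have disjoint supports, and the first claim follows. Next,
\begin{align*}
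F^{flow}&=\Big(\bar F-\sum_iS_i\cP\dvg R_i\Big)+\sum_{i\ne j}\cP\dvg(w_i\otimes w_j)\\
&\quad+\sum_i\big(\cP\dvg(S_iW_i\otimes S_iW_i)-S_i\cP\dvg(W_i\otimes W_i)\big).
\end{align*}
The three terms are $\lesssim\tau^\gamma\delta\mu^{2\alpha}$ in $C^{\alpha-1}$, respectively by Lemma \ref{lem:stress}, the first claim, and \eqref{eq:frame2}.
\end{proof}

\subsection{Estimate on the energy}
\begin{prop}\label{prop:energy}
For $t\ge T_{n+1}$ we have $\big|e(t)-\delta_{n+2}-\|u_{n+1}(t)\|_{L^2}^2\big|\lesssim\delta\mu^{2\alpha}\epsilon$.
\end{prop}
\begin{proof}
Since $S_i$ preserves the $L^2$ norm,
\begin{align*}
\|u_{n+1}\|_{L^2}^2=\|\bar u\|_{L^2}^2+\sum_i\|W_i\|_{L^2}^2+2\langle\bar u,w\rangle+\sum_{i\ne j}\langle w_i,w_j\rangle.
\end{align*}
By \eqref{eq:dual}, $|\langle\bar u,w\rangle|\lesssim\Lambda\delta^{1/2}\mu^{\alpha-1}\le\delta\mu^\alpha\epsilon$. The last sum is controlled by Proposition \ref{prop:flow}. Now take the trace of \eqref{eq:WW} and integrate. The tensor $R_i$ is trace-free, and the oscillating term contributes at most $C\delta\mu^{\alpha-1}$ by Lemma \ref{lem:phase} and \eqref{eq:dual}. So $\sum_i\|W_i\|_{L^2}^2$ differs from $3\rho\Sigma$ by at most $C\delta\mu^{2\alpha}\epsilon$. Finally, \eqref{eq:rho} gives $\|\bar u\|_{L^2}^2+3\rho\Sigma=e-\delta_{n+2}$ for $t\ge T_{n+1}$.
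\end{proof}

\section{Proof of Proposition \ref{prop:it}}

The field $u_{n+1}=\bar u+w$ is admissible and has the mean of $\uin$. Estimate \eqref{eq:incr} follows from \eqref{eq:ubardiff} and \eqref{eq:W}. We check the four inductive conditions at level $n+1$, for $a$ large.

By \eqref{eq:ubar} and \eqref{eq:W},
\begin{align*}
\|u_{n+1}\|_{1+\alpha}\lesssim\Lambda_n+\delta_{n+1}^{1/2}\lambda_{n+1}^{1+\alpha}\ll\Lambda_{n+1},
\end{align*}
which gives \eqref{eq:I1}. By \eqref{eq:decomp}, Propositions \ref{prop:trans}, \ref{prop:osc} and \ref{prop:flow}, and \eqref{eq:gain},
\begin{align*}
\|F[u_{n+1}]\|_{\alpha-1}\lesssim\delta\mu^{2\alpha}\epsilon\ll\delta_{n+2}\lambda_{n+1}^{-\alpha},
\end{align*}
which gives \eqref{eq:I2}. By (a) we have $u_{n+1}(0)=J_\ell\uin$, so \eqref{eq:I3} follows from \eqref{eq:moll} and \eqref{eq:datumgain}. Proposition \ref{prop:energy} and \eqref{eq:gain} show that $e-\|u_{n+1}\|_{L^2}^2\in[\frac12\delta_{n+2},2\delta_{n+2}]$ for $t\ge T_{n+1}$. This is \eqref{eq:I4}, because $K\ge2$.

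It remains to check causality. The times $t_i$ and all cutoffs are deterministic. The fields $u^{(i)}$ and $\Phi_i$ solve equations forward in time, and they are used only after their initial times $t_i$ and $t_{i-1}$. They are limits of Picard iterations, hence measurable functions of their data. Every other operation acts at a fixed time $t$ on these fields, on $e(t)$, and on the driver between $t_{i-1}$ and $t$. The proof is complete. \qed

\appendix

\section{It\^o formulation and energy conservation}

\begin{prop}\label{prop:ito}
Let $u$ be adapted and divergence-free, with paths in $C([0,\infty),C^\vartheta)$ for some $\vartheta>0$. If $u$ satisfies \eqref{eq:mild}, then it is a solution in the sense of Definition \ref{def:sol}.
\end{prop}
\begin{proof}
For smooth divergence-free $h$, let $Y^h(t)=S(t)^{-1}h$. This is an adapted process, continuous with values in $C^\infty$. By Proposition \ref{prop:S}, $\langle f,Y^h\rangle=\langle Sf,h\rangle$ for all smooth divergence-free $f$. The It\^o form of \eqref{eq:linear} therefore gives
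\begin{align*}
dY^h=\sum_kY^{G_kh}dB^k+\frac12\sum_kY^{G_k^2h}dt\qquad\text{in }H^1.
\end{align*}
By \eqref{eq:mild}, $v=S^{-1}u$ is adapted and $C^1$ in time with values in $H^{-1}$. Also
\begin{align*}
\langle\partial_tv,Y^h\rangle=-\langle\cP\dvg(u\otimes u),h\rangle=\langle u,(u\cdot\nabla)h\rangle.
\end{align*}
The product rule applied to $\langle u,h\rangle=\langle v,Y^h\rangle$ now yields the identity in Definition \ref{def:sol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We may assume that $\vartheta<1$. The field $J_\ell u$ has finitely many Fourier modes. Using the skew-symmetry of $G_k$, the finite dimensional It\^o formula gives
\begin{align*}
d\|J_\ell u\|_{L^2}^2=2\langle u,(u\cdot\nabla)J_\ell^2u\rangle dt+\sum_k\langle u,[G_k,J_\ell^2]u\rangle dB^k+\frac12\sum_k\langle u,[G_k,[G_k,J_\ell^2]]u\rangle dt.
\end{align*}
The commutator estimate of \cite{CET} states that $|\langle u,(u\cdot\nabla)J_\ell^2u\rangle|\lesssim\ell^{3\vartheta-1}\|u\|_\vartheta^3$.

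In the other two terms we may replace $J_\ell^2$ by $J_\ell^2-\Id$ and, by \eqref{eq:Hk}, $G_k$ by $\sigma_k\cdot\nabla-H_k$. The symbol of $J_\ell^2-\Id$ vanishes on a ball of radius comparable to $1/\ell$. So this operator is $O(\ell^{1/4})$ in every seminorm of $\Psi^{1/4}$. Commutation with $\sigma_k\cdot\nabla-H_k$ is continuous on $\Psi^{1/4}$. Hence both integrands are bounded by
\begin{align*}
C\ell^{1/4}\|u\|_{L^2}\|u\|_{H^{1/4}}\lesssim\ell^{1/4}\|u\|_{L^2}\|u\|_\vartheta,
\end{align*}
which tends to zero in $L^2_{loc}([0,\infty))$ almost surely. As $\ell\to0$, all three integrals thus tend to zero in probability. So the energy identity holds almost surely for each $t$, and then for all $t$ by continuity.
\end{proof}

\section{H\"older and Besov estimates}\label{app:besov}

We use Littlewood--Paley blocks $\Delta_j$ and Bony's decomposition $fg=f\prec g+g\prec f+f\odot g$, where $f\prec g=\sum_jf_{<j-1}\Delta_jg$. By \cite[Theorems 2.82 and 2.85]{BCD},
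\begin{gather*}
\|f\prec g\|_r\lesssim\|f\|_{L^\infty}\|g\|_r,\qquad\|f\prec g\|_{r+r'}\lesssim\|f\|_{r'}\|g\|_r\quad(r'<0),\\
\|f\odot g\|_{r+r'}\lesssim\|f\|_{r'}\|g\|_r\quad(r+r'>0),
\end{gather*}
where integer indices refer to $B^r_{\infty,\infty}$. If $\dvg U=0$, then, with summation over $l$,
\begin{align}\label{eq:bony}
U\cdot\nabla f=U^l\prec\partial_lf+\partial_lf\prec U^l+\partial_l(U^l\odot f).
\end{align}

\begin{lem}
If $\dvg y=0$, then
\begin{align}\label{eq:product}
\|y\cdot\nabla f\|_{\alpha-1}\lesssim\|y\|_{\alpha-1}\|f\|_{1+\alpha}.
\end{align}
If $\partial_tf+V\cdot\nabla f=g$, with $V$ smooth in space and divergence-free, then for $r\in\cI_\alpha$ and $s\le t$,
\begin{align}\label{eq:transport}
\|f(t)\|_r\lesssim\|f(s)\|_r+\int_s^t\big(\|g\|_r+\cM_r(V,f)\big).
\end{align}
\end{lem}
\begin{proof}
Use \eqref{eq:bony} with $U=y$. The three terms are bounded by $C\|y\|_{\alpha-1}\|f\|_{1+\alpha}$ in $C^{2\alpha-1}$, $C^{\alpha-1}$ and $C^{2\alpha-1}$ respectively. This proves \eqref{eq:product}.

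For \eqref{eq:transport}, apply the maximum principle to $(\partial_t+V\cdot\nabla)\Delta_jf=\Delta_jg+[V\cdot\nabla,\Delta_j]f$. Then use $2^{jr}\|[V\cdot\nabla,\Delta_j]f\|_{L^\infty}\lesssim\cM_r(V,f)$, which holds for $r>-1$ and divergence-free $V$ by \cite[Lemma 2.100]{BCD}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:algebra}, part iii)]
We may work with complex valued fields. Expanding the symbol in Fourier series in $x$, write an element of $\Psi^0$ as $\sum_{m\in\Z^3}e^{im\cdot x}H_m$. Here the $H_m$ are Fourier multipliers of order zero, whose symbol seminorms decay faster than any power of $|m|$. By submultiplicativity and completeness it is enough to treat the two factors separately.

Multiplication by $e^{im\cdot x}$ is bounded on $C^r$, with norm growing polynomially in $m$. Its commutator with $U\cdot\nabla$ is multiplication by $i(m\cdot U)e^{im\cdot x}$. Since $\|U^lf\|_r\lesssim\cM_r(U,f)$ for $r\in\cI_\alpha$, its norms in $\cA$ grow polynomially too.

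Let now $H$ be a Fourier multiplier of order zero. It is bounded on every $C^r$ \cite[Proposition 2.78]{BCD}. All constants below are controlled by finitely many seminorms of its symbol. Let $E_Uf$ be the sum of the last two terms in \eqref{eq:bony}. We have
\begin{gather*}
\|\partial_lf\prec U^l\|_r\lesssim\|f\|_r\|U\|_{1+\alpha}\quad(r\le\alpha),\qquad\|\partial_lf\prec U^l\|_r\lesssim\|f\|_{1+\alpha}\|U\|_r\quad(r\ge1+\alpha),\\
\|U^l\odot f\|_{r+1+\alpha}\lesssim\|U\|_{1+\alpha}\|f\|_r,
\end{gather*}
the last one because $r+1+\alpha\ge2\alpha>0$. Thus $\|E_Uf\|_r\lesssim\cM_r(U,f)$, and the same bound holds for $HE_Uf$ and $E_UHf$.

The remaining part of $[U\cdot\nabla,H]f$ is $\sum_j[U^l_{<j-1},H\tilde\Delta_j]\partial_l\Delta_jf$. Here $\tilde\Delta_j$ is an enlarged dyadic block, acting as the identity on $\Delta_jf$ and on $U^l_{<j-1}\partial_l\Delta_jf$. The kernel $k_j$ of $H\tilde\Delta_j$ satisfies $\int|x||k_j(x)|dx\lesssim2^{-j}$. So the $j$-th term is bounded by $C\|\nabla U\|_{L^\infty}\|\Delta_jf\|_{L^\infty}$. Its spectrum lies in an annulus of size $2^j$. Hence the sum has $C^r$ norm $\lesssim\|U\|_{1+\alpha}\|f\|_r$.
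\end{proof}

\end{document}
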